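\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\KK}{\mathbb K}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Sch}{\mathscr S}
\newcommand{\T}{\mathcal T}
\newcommand{\HH}{\mathcal H}
\newcommand{\g}{\mathfrak g}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand*\diff{\mathop{}\!\mathrm{d}}

\begin{document}

\title[Singular integrals characterizing the Hardy space]{Singular integrals characterizing the Hardy space of a homogeneous group}
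\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the sufficient condition of Christ and Geller for a system of singular integrals to characterize the Hardy space $H^1$ of a homogeneous group is also necessary. This extends a theorem of Janson on $\R^n$ to all homogeneous groups. On a graded group the condition can be tested in the irreducible unitary representations. Using the stratification of the unitary dual, we prove that a system which passes the test on the characters passes it everywhere after an arbitrarily small perturbation. We deduce the least number of operators in a characterizing system.
\end{abstract}
\maketitle

\section*{Introduction}

This paper determines which systems of singular integrals characterize the Hardy space $H^1$ of a homogeneous group. On $\R^n$, Fefferman and Stein \cite{FeS} showed that an integrable function lies in $H^1$ exactly when its Riesz transforms are integrable. One may replace the identity and the Riesz transforms by Fourier multipliers $\theta_1,\dots,\theta_m$, homogeneous of degree $0$ and smooth away from the origin. Such a system characterizes $H^1(\R^n)$ if and only if:
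$$\operatorname{rank}\begin{pmatrix}\theta_1(\xi)&\cdots&\theta_m(\xi)\\ \theta_1(-\xi)&\cdots&\theta_m(-\xi)\end{pmatrix}=2\qquad\text{for all }\xi\neq0.$$
The necessity is due to Janson \cite{Janson} and the sufficiency to Uchiyama \cite{Uchiyama}. A version for divergence-free forms was given in \cite{GHL}.

Hardy spaces on homogeneous groups were developed by Folland and Stein \cite{FS}, and in 1984 Christ and Geller \cite{CG} carried Uchiyama's half of the theorem over to this setting. Let $K$ be an $m\times k$ matrix of singular integrals with real homogeneous kernels on such a group $G$. Complex systems are included by writing $\CC=\R^2$. In matrix notation, the condition of Christ and Geller asks that for every unit vector $\nu\in\R^m$ there be a $k\times m$ matrix $L_\nu$ of singular integrals such that:
\begin{equation}\tag{CG}\label{CG}
L_\nu K=I,\qquad L_\nu\nu=0.
\end{equation}
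They verified it for the identity together with the Riesz transforms of a stratified group. To our knowledge it has remained open whether \eqref{CG} is necessary in the non-commutative case. Janson's proof uses the fact that a product of characters is a character. This obstacle is pointed out by Dziuba\'nski and Hejna \cite{DH}, who ask the corresponding question for the Dunkl transform.

We prove that on every homogeneous group \eqref{CG} is equivalent to the estimate:
$$\|f\|_{H^1}\leq C\|Kf\|_{L^1},\qquad f\in H^1(G,\R^k).$$
For a system $K=(I,T)$ containing the identity, it is also equivalent to the equality $H^1=\{f\in L^1: Tf\in L^1\}$ and to a theorem of F.~and M.~Riesz type for $K$ (Theorem \ref{Main}). When \eqref{CG} fails we construct a singular measure by a kind of Riesz product, in which the characters are replaced by Gaussian random fields.

On a graded group we then express the condition through representation theory. Writing $P_\nu$ for the orthogonal projection onto $\nu^\perp$, it becomes:
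$$P_\nu\,\pi(K)\ \text{ is injective for all }\pi\in\widehat G\setminus\{1\}\text{ and all unit vectors }\nu\in\R^m.$$
On the characters this is Janson's condition. The infinite dimensional representations impose further restrictions, already on the Heisenberg group. We show however that these can always be met by an arbitrarily small perturbation of $K$ (Theorem \ref{Density}). The perturbation is built one stratum of $\widehat G$ at a time. As a consequence the least size of a characterizing system depends on $G$ only through $b=\dim G/[G,G]$. It equals $b+1$ for real valued functions, and for vector valued functions it is given by the generalized vector field problem on $\R\mathbb P^{b-1}$ (Corollary \ref{Number}).

The sufficiency of \eqref{CG} is the theorem of \cite{CG}. Since we need it for matrices, we include a short proof which avoids the constructive decomposition of $\BMO$ used in \cite{Uchiyama,CG}. It is modelled on martingale arguments such as those of \cite{Garsia,Janson}. The spectrum of the $C^*$-algebra of singular integrals on a graded group was computed by Fermanian-Kammerer and Fischer \cite{FF}, see also Ewert \cite{Ewert}. The decomposition of this algebra on which our perturbation argument rests is due to Cren \cite{Cren}.

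\section{Singular integrals on homogeneous groups}

Let $G$ be a homogeneous group. It is a connected, simply connected nilpotent Lie group with a group of automorphisms $(\delta_t)_{t>0}$ acting diagonally on the Lie algebra $\g$, with eigenvalues $t^{a_j}$ for some real numbers $a_j\geq1$. The group is graded if the $a_j$ are integers. We put $Q=\sum a_j$ and fix a symmetric homogeneous norm with $|xy|\leq|x|+|y|$, see \cite{HS}. Our conventions are:
$$f*g(x)=\int_G f(y)g(y^{-1}x)\diff y,\qquad g_t=t^{-Q}g\circ\delta_{1/t},\qquad \check g(x)=g(x^{-1}).$$
If $f$ is vector valued and $g$ is matrix valued, the matrix is applied to the vector. We write $\Sch$ for the Schwartz space and $\Sch_0$ for the subspace of functions whose moments all vanish. The latter is dense in $L^2$.

The Hardy space $H^1$ consists of the tempered distributions whose grand maximal function is integrable. We use the following standard facts from \cite{FS}.
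\begin{itemize}
\item The space $H^1$ embeds continuously in $L^1$, its dual is $\BMO$, and $H^1\cap L^2$ is dense in it.
\item If $\mu$ is a finite measure and $\sigma\in\Sch$ has integral zero, then $\mu*\sigma\in H^1$.
\item A limit in $\Sch'$ of a bounded sequence of $H^1$ belongs to $H^1$. We call this the Fatou property.
\item For $\Phi\in\Sch$ and $R>0$, the function $x\mapsto\sup_{t>0}\sup_{|y^{-1}x|\leq Rt}|f*\Phi_t(y)|$ has $L^1$ norm at most $C_{\Phi,R}\|f\|_{H^1}$.
\end{itemize}

\begin{definition}
A singular integral is an operator $Tf=f*\kappa$, where $\kappa$ is a distribution which is homogeneous of degree $-Q$ and smooth away from the identity. It is real if $\kappa$ is real. We denote the set of singular integrals by $\T$.
\end{definition}

\begin{theorem}[Folland, Stein; Christ, Geller; G\l owacki]\label{Calculus}\leavevmode
\begin{itemize}
\item[a)] The set $\T$ is a unital $*$-algebra of bounded operators on $L^2$. Its elements are bounded on $H^1$.
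\item[b)] If $\kappa$ is the kernel of an element of $\T$ and $\psi\in\Sch_0$, then $\psi*\kappa$ and $\kappa*\psi$ are in $\Sch_0$.
\item[c)] If $T\in\T$ is invertible on $L^2$, then $T^{-1}\in\T$.
\end{itemize}
\end{theorem}

For a) and b) see \cite[Ch.~6]{FS}, \cite{CG}, \cite[Prop.~2.2]{CGGP} and \cite{CoG}. Point c) is proved in \cite{CG} for graded groups. In general it follows from the inverse-closedness of the algebra of Calder\'on--Zygmund kernels \cite{Glowacki}, because $T^{-1}$ commutes with the dilations.

If $f$ is a finite measure, we define the distribution $Tf$ by $\langle Tf,g\rangle=\langle f,g*\check\kappa\rangle$. This makes sense because $g*\check\kappa\in C_0(G)$ for $g\in\Sch$.

\begin{definition}
A system is an $m\times k$ matrix $K$ of real singular integrals. It is admissible if, for every $\nu$ in the unit sphere $\Sph^{m-1}$ of $\R^m$, the operator $P_\nu K$ is bounded below on $L^2(G)^k$. Here $P_\nu$ is the orthogonal projection onto $\nu^\perp$.
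\end{definition}

We write $K=(I,T)$ for a system whose first $k$ rows form the identity matrix.

\begin{lemma}\label{LeftInverse}
A system is admissible if and only if it satisfies \eqref{CG}.
\end{lemma}

\begin{proof}
Condition \eqref{CG} gives $L_\nu P_\nu K=I$, hence admissibility. For the converse, note that a positive invertible element of $M_k(\T)$ has its inverse in $M_k(\T)$. Indeed its first diagonal entry and the corresponding Schur complement are positive and invertible, so this follows from Theorem \ref{Calculus}~c) by induction on $k$. We can therefore take $L_\nu=(K^*P_\nu K)^{-1}K^*P_\nu$.
\end{proof}

We will measure $H^1$ norms with the square functions:
$$g_\sigma f(x)=\left(\int_0^\infty|f*\sigma_t(x)|^2\frac{\diff t}t\right)^{1/2}.$$

\begin{theorem}[{\cite[Ch.~7]{FS}, \cite[Thm.~1.1]{Sato}, \cite{HRRV}}]\label{LP}
If $\sigma\in\Sch$ has integral zero, then $g_\sigma$ is bounded from $H^1$ to $L^1$. There exists $\psi\in\Sch_0$ such that $\|f\|_{H^1}\leq C\|g_\psi f\|_1$ for all $f\in H^1$.
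\end{theorem}

The upper bound survives if one takes a supremum over $\sigma$ inside the integral, as in Wilson's intrinsic square function \cite{Wilson}.

\begin{lemma}\label{Grand}
There is a continuous norm $\|\cdot\|_*$ on $\Sch$ such that the functions
$$A_tf(x)=\sup\left\{|f*\sigma_t(x)| : \sigma\in\Sch,\ \textstyle\int\sigma=0,\ \|\sigma\|_*\leq1\right\}$$
satisfy $\big\|\big(\int_0^\infty (A_tf)^2\frac{\diff t}t\big)^{1/2}\big\|_1\leq C\|f\|_{H^1}$.
\end{lemma}

\begin{proof}
On the Fr\'echet space of Schwartz functions with integral zero, the seminorm $\sigma\mapsto\|g_\sigma\|_{H^1\to L^1}$ is finite, and it is lower semicontinuous by Fatou's lemma. It is thus continuous. Identify $G$ with $\R^n$ by exponential coordinates and let $h_\alpha$ be the Hermite functions. Fix $\chi\in\Sch$ with integral $1$ and put $\sigma^\alpha=h_\alpha-(\int h_\alpha)\chi$. Schwartz seminorms of $h_\alpha$ grow polynomially in $|\alpha|$, so for some $r$ we have $\|g_{\sigma^\alpha}f\|_1\leq C(1+|\alpha|)^r\|f\|_{H^1}$. Set:
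$$\|\sigma\|_*=\sup_\alpha\,(1+|\alpha|)^{r+n+1}|\langle\sigma,h_\alpha\rangle|.$$
If $\int\sigma=0$ then $\sigma=\sum\langle\sigma,h_\alpha\rangle\sigma^\alpha$ in $\Sch$. Hence $A_tf\leq\sum_\alpha(1+|\alpha|)^{-r-n-1}|f*\sigma^\alpha_t|$, and we conclude by Minkowski's inequality.
\end{proof}

\section{The Hardy space estimate for admissible systems}

In this section we prove that admissible systems characterize $H^1$. We smooth $F=Kf$ at larger and larger scales and record the loss in the triangle inequality. The total loss is controlled by $\|F\|_1$. Where the loss is small, the smoothed function points almost in a single direction $\nu$, and \eqref{CG} recovers $f$ from the components orthogonal to $\nu$. We first need an approximate identity in which each scale is an average of the previous one.

\begin{lemma}\label{Refinable}
There is a probability density $\varphi\in C_c^\infty(G)$ with the following property. For every $N\geq1$ there is a probability density $\omega\in C_c^\infty(G)$, supported in $\{|x|\leq2^N\}$ and positive on $\{|x|<2^{N-1}\}$, such that $\varphi_{2^N}=\varphi_{2^{-N}}*\omega$.
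\end{lemma}

\begin{proof}
Let $\eta$ be a smooth probability density which is positive exactly on $\{|x|<1\}$. Let $Y_1,Y_2,\dots$ be independent with density $\eta$. The products $Z_n=\delta_{2^{-n}}(Y_n)\cdots\delta_{1/4}(Y_2)$ satisfy $|Z_{n'}Z_n^{-1}|\leq2^{-n}$ for $n'>n$, so they converge to a bounded random variable $Z$. The variable $Z\,\delta_{1/2}(Y_1)$ has a density $\varphi\in C_c^\infty(G)$, and $\delta_2(Z)$ has the same law. Applying $\delta_2$ gives $\varphi_2=\varphi*\eta$. We can thus take:
$$\omega=\eta_{2^{-N}}*\eta_{2^{-N+1}}*\cdots*\eta_{2^{N-1}}.$$
This function is positive wherever its last factor is, since the product of the other factors gives positive mass to every neighborhood of the identity.
\end{proof}

\begin{proposition}\label{Sufficiency}
If $K$ is admissible, then $\|f\|_{H^1}\leq C\|Kf\|_1$ for all $f\in H^1(G,\R^k)$.
\end{proposition}

\begin{proof}
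Put $F=Kf\in H^1(G,\R^m)$ and let $\psi$ be as in Theorem \ref{LP}. Let $\ell_\nu$ be the kernel of the operator $L_\nu$ in \eqref{CG}, and put $\rho^\nu=\ell_\nu*\psi$. This is a $k\times m$ matrix with entries in $\Sch_0$. It satisfies $\rho^\nu P_\nu=\rho^\nu$ and, since $f=L_\nu F$:
\begin{equation}\label{Reproduce}
f*\psi_t=F*\rho^\nu_t\qquad\text{for all }\nu\in\Sph^{m-1},\ t>0.
\end{equation}

Fix $\eps>0$. For a matrix, $\|\cdot\|_*$ will denote the largest norm of an entry. Given $\nu_0$, choose a smooth compactly supported matrix $\tau$ with integral zero such that $\|\rho^{\nu_0}-\tau P_{\nu}\|_*<\eps$ for $\nu=\nu_0$. The inequality persists for $\nu$ near $\nu_0$. By compactness we obtain finitely many pairs $(\nu_i,\tau^i)$ such that every $\nu$ satisfies $\|\rho^{\nu_i}-\tau^iP_\nu\|_*<\eps$ for some $i$. Now take $N$ so large that every $\tau^i$ is supported in $\{|x|<2^{N-1}\}$ and that $\|(\tau^i-\varphi_{2^{-N}}*\tau^i)P_\nu\|_*<\eps$ for all $i$ and $\nu$. With $\omega$ as in Lemma \ref{Refinable} we have $|\tau^i|\leq C_\eps\omega$.

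Put $U^t=F*\varphi_{2^{-N}t}$. Given $\nu$, choose $i$ as above. The matrix $\sigma=\rho^{\nu_i}-\varphi_{2^{-N}}*\tau^iP_\nu$ has integral zero and $\|\sigma\|_*\leq2\eps$. By \eqref{Reproduce} we have $f*\psi_t=F*\sigma_t+(P_\nu U^t)*\tau^i_t$. Hence, for all $x$, $t$ and $\nu$:
\begin{equation}\label{Pointwise}
|f*\psi_t(x)|\leq C\eps\sum_{j=1}^mA_tF_j(x)+C_\eps\,|P_\nu U^t|*\omega_t(x),
\end{equation}
where $C$ does not depend on $\eps$.

We now introduce the loss in the triangle inequality and a maximal function:
$$D(x,t)=|U^t|*\omega_t(x)-|U^t*\omega_t(x)|\geq0,\qquad MF(x)=\sup_{t>0}\ \sup_{|y^{-1}x|\leq2^Nt}|U^t(y)|.$$
Given $(x,t)$, choose $\nu$ with $\nu\cdot(U^t*\omega_t)(x)=|U^t*\omega_t(x)|$. Then $D(x,t)=(|U^t|-\nu\cdot U^t)*\omega_t(x)$. Every $u\in\R^m$ satisfies $|P_\nu u|^2\leq2|u|(|u|-\nu\cdot u)$, so the Cauchy--Schwarz inequality gives:
\begin{equation}\label{Defect}
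|P_\nu U^t|*\omega_t(x)\leq\big(2MF(x)D(x,t)\big)^{1/2}.
\end{equation}
Let $h(t)=\|F*\varphi_t\|_1$, so that $0\leq h\leq\|F\|_1$. Since $U^t*\omega_t=F*\varphi_{2^Nt}$, we have $\int_GD(x,t)\diff x=h(2^{-N}t)-h(2^Nt)$. For $0<r<R$ it follows that:
$$\int_r^R\!\!\int_GD(x,t)\diff x\frac{\diff t}t=\int_{2^{-N}r}^{2^Nr}h(t)\frac{\diff t}t-\int_{2^{-N}R}^{2^NR}h(t)\frac{\diff t}t\leq 2N\log2\,\|F\|_1.$$
Insert \eqref{Defect} in \eqref{Pointwise}, take the norm in $L^2(\diff t/t)$ and integrate in $x$. Using Lemma \ref{Grand}, the Cauchy--Schwarz inequality and the bounds $\|MF\|_1\leq C_\eps\|F\|_{H^1}$ and $\|F\|_{H^1}\leq C\|f\|_{H^1}$, we get:
$$\|f\|_{H^1}\leq C\|g_\psi f\|_1\leq C'\eps\|f\|_{H^1}+C'_\eps\|f\|_{H^1}^{1/2}\|F\|_1^{1/2}.$$
The constant $C'$ is independent of $\eps$, and the choice $\eps=1/(2C')$ ends the proof.
\end{proof}

\begin{corollary}\label{Measures}
Let $K$ be admissible. If $f$ and $Kf$ are finite measures, then $f\in H^1$.
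\end{corollary}

\begin{proof}
Let $\kappa$ be the kernel of $K$. The functions $\varphi*\kappa$ and $\kappa*\varphi$ are smooth. By homogeneity and the mean value theorem, both are equal to $\kappa(x)+O(|x|^{-Q-1})$ at infinity. Their difference is therefore integrable. The identity
$$K(f*\varphi_s)=(Kf)*\varphi_s+f*(\varphi*\kappa-\kappa*\varphi)_s$$
shows that $\|K(f*\varphi_s)\|_1$ is bounded independently of $s$. The functions $f*(\varphi_{1/n}-\varphi_n)$ lie in $H^1$, so by Proposition \ref{Sufficiency} they are bounded in $H^1$. They converge to $f$ in $\Sch'$, and the Fatou property applies.
\end{proof}

\section{Construction of a singular measure}

We now turn to the necessity. Suppose that $K\psi$ is nearly parallel to $\nu$ in the $L^2$ sense. Convolving $\psi$ with white noise converts this into a statement about the law of a Gaussian vector at each point. This will allow us to multiply a density $a\geq0$ by a random factor close to $1$, while the increment of $a\nu$ stays almost in the range of $K$. Iterating gives a random Riesz product in the spirit of \cite{Kahane}.

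In this section $\gamma,\gamma_1,\gamma_2,\dots$ are independent standard Gaussian variables and $B\subset G$ is a closed ball of measure $1$.

\begin{lemma}\label{Gauss}
Let $a\geq0$ be a bounded measurable function vanishing outside $B$, and let $\Theta$ be a finite set of real Schwartz functions. There are numbers $t_n\to0$ and random functions $w_n$, each a finite linear combination of the $\gamma_j$ with coefficients in $L^2(B,\R)$, such that for every $\theta\in\Theta$:
\begin{itemize}
\item[a)] the standard deviation of the centered Gaussian variable $w_n*\theta_{t_n}(x)$ converges, as a function of $x$, to $\|\theta\|_2\,a$ in $L^1(G)$;
\item[b)] for every $g\in L^2(G)$ we have $\E|\langle w_n*\theta_{t_n},g\rangle|\to0$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $(e_j)$ be an orthonormal basis of $L^2(B,\R)$ and put $w=t^{Q/2}a\sum_{j\leq J}\gamma_je_j$. By Parseval's identity, as $J\to\infty$ the standard deviation of $w*\theta_t(x)$ increases to:
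$$s(x,t)=\Big(t^Q\int_Ga(y)^2\theta_t(y^{-1}x)^2\diff y\Big)^{1/2}=\big(a^2*(\theta^2)_t(x)\big)^{1/2}.$$
This function is integrable in $x$, so the convergence holds in $L^1$. As $t\to0$ we have $s(\cdot,t)^2\to\|\theta\|_2^2a^2$ in $L^1$. Since $|\sqrt p-\sqrt q|\leq\sqrt{|p-q|}$, we get $s(\cdot,t)\to\|\theta\|_2a$ in $L^1$ of any compact neighborhood of $B$. Outside such a neighborhood $s(x,t)\leq Ct(1+|x|)^{-Q-1}$ for $t\leq1$, by the rapid decay of $\theta$. We obtain a) by taking $t_n=1/n$ and $J=J_n$ large enough. For b), Bessel's inequality gives:
\[\E|\langle w*\theta_t,g\rangle|^2\leq t^Q\|a\,(g*\check\theta_t)\|_2^2\leq t^Q\|a\|_\infty^2\|\theta\|_1^2\|g\|_2^2.\qedhere\]
\end{proof}

We will apply this with $\psi\in\Sch_0(G,\R^k)$ to the random functions:
\begin{equation}\label{RandomFunctions}
f_n=w_n*\psi_{t_n}\in H^1(G,\R^k),\qquad Kf_n=w_n*(K\psi)_{t_n}.
\end{equation}
The second equality holds because $K$ commutes with left translations and dilations. The components of $K\psi$ are Schwartz functions by Theorem \ref{Calculus}.

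\begin{corollary}\label{BoundedBelow}
If $\|f\|_1\leq C\|Kf\|_1$ for all $f\in H^1(G,\R^k)$, then $K$ is bounded below on $L^2$.
\end{corollary}

\begin{proof}
Take $a=1_B$ and let $\Theta$ consist of the components of $\psi$ and $K\psi$. For $\theta\in\Theta$ we have $\E\|w_n*\theta_{t_n}\|_1\to\E|\gamma|\,\|\theta\|_2$. Applying the hypothesis to \eqref{RandomFunctions} and taking expectations gives $\|\psi\|_2\leq C'\|K\psi\|_2$, with $C'$ independent of $\psi$. We conclude by density of $\Sch_0$.
\end{proof}

The next lemma produces one factor of the product.

\begin{lemma}\label{Step}
There is an absolute constant $\eps_*>0$ with the following property. Assume that $K$ is bounded below on $L^2$ and that $P_\nu K$ is not. Let $0<\eps\leq\eps_*$, let $a\geq0$ be bounded and vanish outside $B$, with $\int a>0$, and let $E_0,\dots,E_r\subset B$ be measurable. Then there exist $f\in H^1(G,\R^k)$ and a bounded function $a'\geq0$ vanishing outside $B$ such that:
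\begin{gather*}
\|Kf-(a'-a)\nu\|_1\leq\eps^3\int a,\qquad\Big|\int_{E_i}(a'-a)\Big|\leq\eps^3\int a\quad(0\leq i\leq r),\\
\int\sqrt{a'}\leq\Big(1-\frac{\eps^2}{16}\Big)\int\sqrt a.
\end{gather*}
\end{lemma}

\begin{proof}
By hypothesis the ratio $\|P_\nu K\psi\|_2/\|K\psi\|_2$ takes arbitrarily small values on $\Sch_0(G,\R^k)\setminus\{0\}$. We can therefore choose $\psi$ such that:
$$\|\nu\cdot K\psi\|_2=\eps,\qquad\sum_{j=1}^m\|(P_\nu K\psi)_j\|_2\leq\eps^6.$$
Apply Lemma \ref{Gauss} to $\nu\cdot K\psi$ and to the components of $P_\nu K\psi$. With $f_n$ as in \eqref{RandomFunctions}, put:
$$u_n=\nu\cdot Kf_n,\qquad a'_n=1_B\,(a+u_n)_+,\qquad R_n=\|Kf_n-(a'_n-a)\nu\|_1.$$
Each realization of $u_n$ is bounded, so the same holds for $a'_n$. We have:
$$R_n\leq\|P_\nu Kf_n\|_1+\int_B(a+u_n)_-+\int_{G\setminus B}|u_n|.$$
The variable $u_n(x)$ has the law of $s_n(x)\gamma$, where $s_n\to\eps a$ in $L^1$. Since $(1+s)_-\leq s^6$ for all $s\in\R$, and $\E\gamma^6=15$, we obtain:
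$$\limsup_n\E R_n\leq\big(\eps^6+\E(1+\eps\gamma)_-\big)\int a\leq16\,\eps^6\int a.$$
The function $s\mapsto s_+^{1/2}$ is H\"older continuous of exponent $1/2$, and $(1+s)_+^{1/2}\leq1+\frac s2-\frac{s^2}8+C|s|^3$ on $\R$. As $B$ has finite measure, this gives:
$$\lim_n\E\int\sqrt{a'_n}=\E(1+\eps\gamma)_+^{1/2}\int\sqrt a\leq\Big(1-\frac{\eps^2}8+C\eps^3\Big)\int\sqrt a.$$
Consider the following sum of two non-negative random variables:
$$Z_n=\frac{\int\sqrt{a'_n}}{\int\sqrt a}+\frac1{\eps^3\int a}\Big(R_n+\sum_{i=0}^r\Big|\int_{E_i}u_n\Big|\Big).$$
By the above and Lemma \ref{Gauss}~b), $\limsup\E Z_n\leq1-\eps^2/8+C'\eps^3$ with an absolute constant $C'$. If $\eps_*$ is small enough, some realization of some $Z_n$ is thus at most $1-\eps^2/16$. We take for $f$ and $a'$ the corresponding realizations of $f_n$ and $a'_n$. All three conclusions follow, since $|\int_{E_i}(a'_n-a)|\leq R_n+|\int_{E_i}u_n|$.
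\end{proof}

\begin{proposition}\label{Singular}
Assume that $K$ is bounded below on $L^2$ and that $P_\nu K$ is not. There is a sequence $g_N\in H^1(G,\R^k)$ such that $Kg_N$ is bounded in $L^1$ and converges weak-$*$ to $\mu\nu+F$, where $F\in L^1(G,\R^m)$ and $\mu$ is a finite positive measure which is not absolutely continuous.
\end{proposition}

\begin{proof}
Let $\eps_n=c\,(n+1)^{-1/2}$ for $n\geq0$, with $0<c\leq\eps_*$ so small that $\sum\eps_n^3\leq1/20$. Start with $a_0=1_B$ and $E_0=B$. Given $a_n$ and $E_0,\dots,E_n$, Lemma \ref{Step} with $\eps=\eps_n$ provides functions $f^{(n)}$ and $a_{n+1}$. By inner regularity we can choose a compact set $E_{n+1}\subset\{a_{n+1}>1/4\}$ such that:
$$\int_{E_{n+1}}a_{n+1}\geq\int a_{n+1}-\frac13.$$
Since $E_0=B$, induction gives $|\int a_n-1|\leq2\sum_{j<n}\eps_j^3\leq1/10$. In particular the construction never stops. For $N\geq n$ we get in the same way:
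$$\int_{E_n}a_N\geq\int_{E_n}a_n-\frac1{10}\geq\frac9{10}-\frac13-\frac1{10}>\frac13.$$
On the other hand the measure of $E_n$ is at most $2\int\sqrt{a_n}$, which tends to $0$ because $\sum\eps_n^2=\infty$. Let $\mu$ be a weak-$*$ limit of a subsequence of $(a_N)$. As $E_n$ is compact we have $\mu(E_n)\geq1/3$ for all $n$, so $\mu$ is not absolutely continuous. Finally put $g_N=\sum_{n<N}f^{(n)}$. The sequence $Kg_N-(a_N-a_0)\nu$ converges in $L^1$ because $\sum\eps_n^3<\infty$. It remains to pass to the same subsequence.
\end{proof}

We can now prove our main result.

\begin{theorem}\label{Main}
Let $G$ be a homogeneous group and $K$ an $m\times k$ system on $G$. The following are equivalent:
\begin{itemize}
\item[i)] there is $C>0$ such that $\|f\|_{H^1}\leq C\|Kf\|_1$ for all $f\in H^1(G,\R^k)$;
\item[ii)] the map $K^*\colon L^\infty(G,\R^m)\to\BMO(G,\R^k)$ is onto;
\item[iii)] $K$ satisfies \eqref{CG};
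\item[iv)] $K$ is admissible.
\end{itemize}
If $K=(I,T)$, they are also equivalent to each of the following:
\begin{itemize}
\item[v)] $H^1(G,\R^k)=\{f\in L^1(G,\R^k): Tf\in L^1\}$;
\item[vi)] whenever $f$ and $Tf$ are finite measures, both are absolutely continuous.
\end{itemize}
\end{theorem}

\begin{proof}
The map in ii) is the adjoint of $K\colon H^1\to L^1$, so i) and ii) are equivalent. Lemma \ref{LeftInverse} is the equivalence of iii) and iv), and Proposition \ref{Sufficiency} shows that iv) implies i).

Assume i). By Corollary \ref{BoundedBelow}, $K$ is bounded below on $L^2$. If iv) failed, we could take the sequence $(g_N)$ of Proposition \ref{Singular}. By i) it is bounded in $H^1$, and hence so is $(Kg_N)$. By the Fatou property the limit $\mu\nu+F$ lies in $H^1\subset L^1$, a contradiction. Thus i) implies iv).

Now let $K=(I,T)$. By Corollary \ref{Measures} and the boundedness of $T$ on $H^1$, iv) implies v) and vi). The right-hand side of v) is a Banach space for the norm $\|Kf\|_1$, so v) implies i) by the open mapping theorem. Finally suppose that iv) fails. Since $K$ is bounded below on $L^2$, Proposition \ref{Singular} applies. The first $k$ components of $Kg_N$ form $g_N$, so $g_N$ converges weak-$*$ to a finite measure $f$. By the definition of $K$ on measures, $Kf=\mu\nu+F$. Hence vi) fails.
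\end{proof}

We say that $K$ characterizes $H^1$ when these conditions hold.

\section{Admissibility and the unitary dual of a graded group}

From now on $G$ is graded, with $\g=\bigoplus\g_r$, and we put $b=\dim\g/[\g,\g]$. Let $\Sigma$ be the $C^*$-algebra obtained as the closure of $\T$ in $\mathcal B(L^2(G))$. A non-trivial irreducible unitary representation $\pi$ of $G$ defines a representation of $\Sigma$. On an operator $T$ with kernel $\kappa$ it is determined by $\pi(T)\pi(\psi)=\pi(\check\kappa*\psi)$ for $\psi\in\Sch_0$.

\begin{theorem}[{Fermanian-Kammerer, Fischer \cite[Prop.~5.6]{FF}; see also \cite{Ewert}}]\label{Spectrum}
This construction induces a homeomorphism from $(\widehat G\setminus\{1\})/\R_+^*$ onto the spectrum of $\Sigma$, where $\R_+^*$ acts by dilations.
\end{theorem}

We call a matrix $K$ over a unital $C^*$-algebra admissible if $K^*P_\nu K$ is invertible for every $\nu\in\Sph^{m-1}$. For systems, viewed as matrices over $\Sigma$, this agrees with the previous definition. Admissibility is an open condition, by compactness of the sphere. If a positive element is not invertible, some pure state vanishes on it, so it has a kernel in some irreducible representation. Therefore $K$ is admissible if and only if every $P_\nu K$ is injective in every irreducible representation. Together with Theorems \ref{Main} and \ref{Spectrum} this gives:

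\begin{corollary}\label{Criterion}
A system $K$ on a graded group characterizes $H^1$ if and only if $P_\nu\pi(K)$ is injective for all $\pi\in\widehat G\setminus\{1\}$ and all $\nu\in\Sph^{m-1}$.
\end{corollary}

The non-trivial characters of $G$ modulo dilations form the unit sphere $\Sph^{b-1}$ of $[\g,\g]^\perp\subset\g^*$. Evaluating a matrix $K$ over $\Sigma$ on them gives a continuous function:
$$\theta_K\colon\Sph^{b-1}\to M_{m\times k}(\CC),$$
which we call the abelian symbol of $K$. It is admissible when $P_\nu\theta_K(\xi)$ is injective for all $\nu$ and $\xi$. This alone does not make $K$ admissible.

\begin{example}\label{Heisenberg}
Let $G$ be the Heisenberg group, with generators $X_1,\dots,X_{2n}$ and non-trivial brackets $[X_j,X_{n+j}]=Z$. Put $\Delta=-\sum X_j^2$. The operators $X_j\Delta^{-1/2}$ and $Z\Delta^{-1}$ are real singular integrals \cite{Folland}. For $\alpha\in\R$ consider:
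$$M=I+\alpha^2(Z\Delta^{-1})^2,\qquad T_j=X_j\Delta^{-1/2}M,\qquad K=(I,T_1,\dots,T_{2n}).$$
The abelian symbol is $(1,\ii\xi)$. It is admissible and does not depend on $\alpha$. Let $\pi$ be a Schr\"odinger representation and suppose $P_\nu\pi(K)v=0$, where $\nu=(\nu_0,\dots,\nu_{2n})$. Choose $c\in\R^{2n}\setminus\{0\}$ orthogonal to $(\nu_1,\dots,\nu_{2n})$ and put $X=\sum c_jX_j$. Then $\pi(X)\pi(\Delta)^{-1/2}\pi(M)v=0$. As $\pi(X)$ has no kernel, $\pi(M)v=0$. Conversely a vector in the kernel of $\pi(M)$ is killed by $P_\nu\pi(K)$ for $\nu=(1,0,\dots,0)$. The operator $\pi(M)$ is diagonal with eigenvalues $1-\alpha^2(n+2\ell)^{-2}$, $\ell\geq0$. Therefore $K$ characterizes $H^1$ if and only if $|\alpha|\notin\{n,n+2,n+4,\dots\}$.
\end{example}

The abelian symbol already restricts the size of a characterizing system. Let $s(b,k)$ be the least $n$ for which there is a continuous odd map from $\Sph^{b-1}$ to the set of injective real $n\times k$ matrices. Equivalently, it is the least $n$ such that the sum of $n$ copies of the tautological line bundle $\lambda$ over $\R\mathbb P^{b-1}$ has $k$ independent sections. Computing it is known as the generalized vector field problem. The Borsuk--Ulam theorem gives $s(b,k)\geq s(b,1)=b$.

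\begin{lemma}\label{Topology}
There exists an admissible continuous function $\theta\colon\Sph^{b-1}\to M_{m\times k}(\CC)$ with $\theta(-\xi)=\overline{\theta(\xi)}$ if and only if $m\geq k+s(b,k)$. It can then be chosen of the form $(I,\ii\beta)$ with $\beta$ real.
\end{lemma}

\begin{proof}
Let $\beta$ be an odd map into the injective real $(m-k)\times k$ matrices and let $\theta=(I,\ii\beta)$. Suppose that $\theta(\xi)v=z\nu$ with $z\in\CC$. If $z=0$ then $v=0$. Otherwise $v/z$ and $\ii\beta(\xi)v/z$ are both real, so $\beta(\xi)v=0$ and again $v=0$. Thus $\theta$ is admissible.

Conversely let $\theta=\alpha+\ii\beta$ be admissible, with $\alpha$ real and even and $\beta$ real and odd. If $x,y\in\R^k$ and $\alpha(\xi)y+\beta(\xi)x=0$, then $\theta(\xi)(x+\ii y)$ is real. It is thus killed by some $P_\nu$, so $x=y=0$. It follows that the orthogonal complements of the ranges of $\alpha(\xi)$ form a stably trivial bundle $E$ of rank $n=m-k$ over $\R\mathbb P^{b-1}$. It also follows that projecting $\beta$ onto $E$ gives an odd family of injective maps $\R^k\to E_\xi$. Its first column is a nowhere vanishing section of $E\otimes\lambda$. The top Stiefel--Whitney class $w_n(E\otimes\lambda)=w_1(\lambda)^n$ therefore vanishes, and $n\geq b$. A stably trivial bundle whose rank exceeds the dimension of the base is trivial. Hence $E$ is trivial and $n\geq s(b,k)$.
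\end{proof}

\section{Perturbation of a system along the strata}

We finally show that the failure seen in Example \ref{Heisenberg} can always be removed by a small perturbation. Identify $\widehat G$ with $\g^*/G$ by Kirillov's map. Let $\Omega_1,\dots,\Omega_d$ be the strata of Pedersen's stratification \cite{Pedersen} of $\g^*\setminus\{0\}$, relative to a complete flag of graded ideals. The stratum of $\xi$ is determined by the radicals of the forms $\xi([\cdot,\cdot])$ on these ideals. Each stratum is invariant under $G$, under the dilations and under $\xi\mapsto-\xi$, and the last one is $[\g,\g]^\perp\setminus\{0\}$. Put $X_j=(\Omega_j/G)/\R_+^*$. The next result builds on \cite{Pedersen,LR}.

\begin{theorem}[{Cren \cite[Sections 1 and 5]{Cren}}]\label{Structure}
Each $\Omega_j/G$ is equivariantly homeomorphic to a dilation invariant subset of $\g^*\setminus\{0\}$, and $X_j$ is locally compact Hausdorff. The sets $X_1\cup\dots\cup X_j$ are the spectra of ideals
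$$\{0\}=\Sigma_0\triangleleft\Sigma_1\triangleleft\cdots\triangleleft\Sigma_d=\Sigma,$$
and $\Sigma_j/\Sigma_{j-1}\cong C_0(X_j,\KK(\HH_j))$. Here $\KK(\HH_j)$ is the algebra of compact operators on a separable Hilbert space, with $\dim\HH_j=\infty$ for $j<d$ and $\HH_d=\CC$.
\end{theorem}

In particular $X_j$ embeds in a sphere, so it is second countable and of finite covering dimension. The quotient map $\Sigma\to\Sigma/\Sigma_{d-1}=C(\Sph^{b-1})$ is the abelian symbol. Finite dimensionality will be used through the following theorem.

\begin{theorem}[{Dixmier, Douady \cite{DD}; see \cite[10.8.7]{Dixmier}}]\label{DDThm}
A separable continuous field of infinite dimensional Hilbert spaces over a compact metrizable space of finite dimension is trivial.
\end{theorem}

Our perturbations have to be real. Conjugation of kernels extends to an antilinear $*$-automorphism $T\mapsto\overline T$ of $\Sigma$, and we call its fixed points real. It exchanges the kernels of $\pi$ and $\overline\pi$, so it acts on the spectrum by the involution $x\mapsto\overline x$ induced by $\xi\mapsto-\xi$. It therefore preserves each $\Sigma_j$.

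\begin{lemma}\label{Free}
The involution $x\mapsto\overline x$ has no fixed point.
\end{lemma}

\begin{proof}
Let $\xi\neq0$ and let $r$ be the largest degree with $\xi|_{\g_r}\neq0$. The coadjoint action leaves $\xi|_{\g_r}$ unchanged, and the dilations multiply it by positive numbers. So they cannot send $\xi$ to $-\xi$.
\end{proof}

The next proposition treats one stratum. The idea is that $P_\nu K$ has a finite dimensional kernel and an infinite dimensional cokernel there, which leaves room to send the former into the latter.

\begin{proposition}\label{Stratum}
Let $1\leq j<d$, $A=\Sigma/\Sigma_{j-1}$ and $J=\Sigma_j/\Sigma_{j-1}$. Assume $m\geq k+2$, and let $K\in M_{m\times k}(A)$ be real and admissible modulo $J$. Then there are real matrices $B\in M_{m\times k}(J)$ of arbitrarily small norm such that $K+B$ is admissible.
\end{proposition}

\begin{proof}
Write $J=C_0(X,\KK(\HH))$. An element $a\in A$ is a multiplier of $J$, so it defines a bounded $*$-strongly continuous function $x\mapsto a(x)$ on $X$. The irreducible representations of $A$ are these evaluations and the irreducible representations of $A/J$. Let $\mathcal E$ be the complete metric space of real elements of $K+M_{m\times k}(J)$. For a compact set $C\subset X\times\Sph^{m-1}$ put:
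$$\mathcal E_C=\{K'\in\mathcal E: P_\nu K'(x)\text{ is injective for all }(x,\nu)\in C\}.$$
We will show that $\mathcal E_C$ is open, and that every point has a compact neighborhood $C$ for which $\mathcal E_C$ is dense. Countably many such neighborhoods cover $X\times\Sph^{m-1}$, so the proposition will follow from Baire's theorem.

\emph{Openness.} Choose $c>0$ such that $K^*P_\nu K\geq c$ modulo $J$ for all $\nu$. For $K'\in\mathcal E$ put:
$$e_\nu(K')=(c-K'^*P_\nu K')_+\in M_k(J).$$
This element is norm continuous in $(K',\nu)$ and satisfies $0\leq e_\nu(K')\leq c$ and $K'^*P_\nu K'+e_\nu(K')\geq c$. As $e_\nu(K')(x)$ is compact, $P_\nu K'(x)$ is injective if and only if $\|e_\nu(K')(x)\|<c$. This norm is continuous in $(K',x,\nu)$, so $\mathcal E_C$ is open.

\emph{The cokernel.} Consider the self-adjoint elements:
$$q_\nu=P_\nu-P_\nu K\big(K^*P_\nu K+e_\nu(K)\big)^{-1}K^*P_\nu\in M_m(A).$$
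They depend continuously on $\nu$, and $q_\nu P_\nu=q_\nu$. Modulo $J$, $q_\nu$ is the projection obtained by subtracting from $P_\nu$ the range projection of $P_\nu K$. In particular $q_\nu K'\in M_{m\times k}(J)$ for every $K'\in\mathcal E$.

We claim that $1$ lies in the essential spectrum of $q_\nu(x)$ for every $x$. Evaluation at $x$ induces a unital homomorphism from $A/J$ to the Calkin algebra of $\HH$. Its image has a simple unital quotient. By Theorem \ref{Structure} a simple quotient of $\Sigma$ is isomorphic to some $\KK(\HH_i)$, so this quotient is $\CC$. The resulting character sends $q_\nu$ to a projection of rank $m-1-k\geq1$. Hence $q_\nu(x)$ is a non-zero projection modulo the compact operators, which proves the claim.

\emph{Density.} Fix $(x_0,\nu_0)$. By Lemma \ref{Free}, $x_0$ has a compact neighborhood $Y$ disjoint from its image $Y'$ under the involution. Let $V=\{\nu:\|q_\nu-q_{\nu_0}\|\leq1/4\}$ and $C=Y\times V$. Let $K'\in\mathcal E$ and $0<\eps<1$, and put $C_0=1+(\|K'\|+1)\sqrt{2/c}$. As $(x,\nu)$ ranges over $C$, the operators $e_\nu(K')(x)$ and $q_\nu(x)K'(x)$ range over norm compact sets of compact operators. There are thus finite rank projections $p$ on $\HH^k$ and $p'$ on $\HH^m$ such that, on $C$:
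\begin{equation}\label{Projections}
\|e_\nu(K')(x)(1-p)\|\leq\frac c2,\qquad\|(1-p')q_\nu(x)K'(x)\|\leq\frac\eps{8C_0}.
\end{equation}

For $x\in Y$ put $r(x)=(1-p')q_{\nu_0}(x)(1-p')$ and let $E(x)$ be its spectral subspace for the interval $(1/2,\infty)$. This space is contained in $\ker p'$, and it is infinite dimensional by the claim. The maps $x\mapsto(r(x)-1/2)_+v$, for $v\in\HH^m$, are continuous and their values are dense in $E(x)$. They make $(E(x))_{x\in Y}$ a separable continuous subfield of the constant field $\HH^m$. By Theorem \ref{DDThm} it has arbitrarily many orthonormal continuous sections. We get a norm continuous family of isometries $W(x)\colon p\HH^k\to E(x)\subset\HH^m$. By construction, on $C$:
\begin{equation}\label{Isometries}
W(x)^*=W(x)^*(1-p'),\qquad W(x)^*q_\nu(x)W(x)\geq\frac14.
\end{equation}
Restriction to the compact set $Y\cup Y'$ is a quotient map. So there is $B_0\in M_{m\times k}(J)$ of norm at most $2\eps$ which equals $\eps W(x)p$ on $Y$ and vanishes on $Y'$. Its conjugate vanishes on $Y$. The matrix $B=B_0+\overline{B_0}$ is therefore real, has norm at most $4\eps$, and equals $\eps W(x)p$ on $Y$.

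Let $(x,\nu)\in C$ and suppose that $P_\nu(K'+B)(x)v=0$. We drop $x$ from the notation. The first inequality in \eqref{Projections} gives:
$$\sqrt{c/2}\,\|(1-p)v\|\leq\|P_\nu K'(1-p)v\|=\|P_\nu(K'+B)pv\|\leq(\|K'\|+1)\|pv\|,$$
so $\|v\|\leq C_0\|pv\|$. Applying $W^*q_\nu$ to the equation gives $\eps W^*q_\nu Wpv=-W^*q_\nu K'v$. By \eqref{Isometries} and the second inequality in \eqref{Projections}:
$$\frac\eps4\|pv\|\leq\frac\eps{8C_0}\|v\|\leq\frac\eps8\|pv\|.$$
Hence $pv=0$ and $v=0$. This shows that $K'+B\in\mathcal E_C$, so $\mathcal E_C$ is dense.
\end{proof}

\begin{theorem}\label{Density}
Let $G$ be a graded group. Every real matrix $K\in M_{m\times k}(\Sigma)$ with admissible abelian symbol is a norm limit of systems which characterize $H^1$. In particular, among the systems with admissible abelian symbol, those which characterize $H^1$ form a dense open set for the $L^2$ operator norm.
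\end{theorem}

\begin{proof}
If $G$ is abelian then $K$ is already admissible. Otherwise $b\geq2$, and Lemma \ref{Topology} gives $m\geq k+2$. By hypothesis $K$ is admissible modulo $\Sigma_{d-1}$. We apply Proposition \ref{Stratum} for $j=d-1,\dots,1$ in turn. At each step we lift the perturbation to a matrix over $\Sigma_j$ of small norm, and average it with its conjugate to make it real. This yields real admissible matrices over $\Sigma$ arbitrarily close to $K$. Admissibility is an open condition and systems are dense among the real matrices over $\Sigma$. We conclude with Theorem \ref{Main}.
\end{proof}

\begin{corollary}\label{Number}
Let $G$ be a graded group and $b=\dim G/[G,G]$. There is an $m\times k$ system characterizing $H^1(G,\R^k)$ if and only if $m\geq k+s(b,k)$, and it can then be chosen of the form $(I,T)$. In particular the least number $n$ of real singular integrals $T_1,\dots,T_n$ such that
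$$H^1(G,\R)=\{f\in L^1(G,\R): T_1f,\dots,T_nf\in L^1\}$$
is equal to $b$.
\end{corollary}

\begin{proof}
The lower bound follows from Corollary \ref{Criterion} and Lemma \ref{Topology}. Conversely, lift the symbol $(I,\ii\beta)$ of Lemma \ref{Topology} to a real matrix $(I,T_0)$ over $\Sigma$. By Theorem \ref{Density} it is a limit of admissible systems $(K_1,K_2)$, where we may assume that the $k\times k$ block $K_1$ is invertible. Its inverse $(K_1^*K_1)^{-1}K_1^*$ is a system, by the proof of Lemma \ref{LeftInverse}. Then $(I,K_2K_1^{-1})$ is an admissible system. The last assertion is the case $k=1$, by Theorem \ref{Main}~v).
\end{proof}

On a stratified group $b$ is the dimension of the first layer. The characterization of $H^1$ by Riesz transforms in \cite{CG} thus uses as few real operators as possible.

\end{document}
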